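# Nonlinear Dynamics of Kink Conversion: Small and Large Kink Collisions for All Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytically the kink-antikink collisions in the elliptic deformation $U_\lambda(\chi)$ of the sine-Gordon model, whose small and large kinks have masses $m<M$. Simulations have shown that collisions convert one species into the other. For small $\lambda$ we prove this conversion, determine the final velocities and control the field for all later times. Let $v_*^2=1-m^2/M^2$, and let $\Delta$ be $\lambda^2$ times a fixed power of $|\ln\lambda|$. Small kinks with initial velocity $v$ are reflected when $\Delta\le v^2\le v_*^2-\Delta$, and become large kinks when $v^2\ge v_*^2+\Delta$. Large kinks, however slow, become exactly one pair of small kinks, with $v_f^2=v_*^2+(1-v_*^2)v^2+O(\Delta)$. The estimates are uniform for velocities bounded away from that of light. The main tool is an approximate convexity property of the energy-momentum tensor, valid for every $\lambda\in[0,1)$. It also shows that the energy of any finite-energy solution has a limiting distribution in velocity, and that chains of receding kinks are stable forever.

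## I. Introduction

Kinks are the simplest topological structures of field theory, and their collisions are a basic probe of nonlinear dynamics [1]. In the sine-Gordon model a kink and an antikink cross without radiating. Once integrability is lost, they may be captured, bounce or escape through resonance windows [2]. If the potential supports two species of kinks, a collision may also exchange them. This has been studied in the double sine-Gordon (DSG) model by simulations and by formal perturbation theory [3–5].

Rigorous results are much scarcer. They include the asymptotic stability of single kinks [6,7], the construction and classification of pure multikink solutions in one direction of time [8–10], and the stability of sine-Gordon two-solitons within the integrable model [11]. None of these follows a nonintegrable kink-antikink pair through its collision. The closest result is that of Moutinho [12], who proved that two slow, mutually repelling *kinks* of the $\phi^6$ model bounce almost elastically. There the cores never overlap, and the field is odd, which makes the momentum on a half-line monotone. Both properties fail for a kink and an antikink.

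The model considered here was introduced by Bazeia and Moreira [13]. Its collisions were simulated by Moradi Marjaneh and Bazeia [14]. They found that small kinks are captured, reflected or converted into large kinks as the velocity increases, and that large kinks produced small ones in all their simulations. These findings concern selected parameters and finite times, and no law for the threshold or the final velocity was derived.

In this work we prove such laws for small $\lambda$. Energy conservation gives an obvious necessary condition for conversion. We show that it is also sufficient, up to an error of order $\lambda^2$ times logarithms, and that the products never return or decay. To our knowledge, this is the first proof of the outcome of a kink-antikink collision in a nonintegrable scalar field model. The late-time results, Propositions 1–3, do not require small $\lambda$.

Several ingredients come from earlier work. We use the deformation procedure [15]. Deformed sine-Gordon two-solitons were proposed as initial data for the $\phi^4$ model in Ref. [16]. Separating the collision from the long-time stability problem follows Ref. [17]. Symplectic modulation and localized energy-momentum functionals are established techniques [9,12,18–20]. The new step is to apply the sup-convolution of Ref. [21] to a potential for the energy-momentum tensor.

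In Section II we write the model as a smooth deformation of sine-Gordon. In Section III we state the main theorem, develop the method and apply it to small and large kinks. Section IV contains the conclusions and the questions left open.

## II. The Model

The field obeys $\chi_{tt}-\chi_{xx}+U_\lambda'(\chi)=0$, with [13,14]

$$U_\lambda(\chi)=\frac12\,\frac{\left(2\,\mathrm{cn}^2(\chi,\lambda)-1+\lambda\right)^2}{\mathrm{dn}^2(\chi,\lambda)},\qquad 0\le\lambda<1 .$$

Let $\varphi=\mathrm{am}(\chi,\lambda)$, and define $z$ continuously by $\tan\varphi=\sqrt{(1+\lambda)/(1-\lambda)}\,\tan z$. With $s=\cos2z$,

$$\frac{d\varphi}{dz}=\frac{\sqrt{1-\lambda^2}}{1-\lambda s},\qquad \lambda+\cos2\varphi=\frac{(1-\lambda^2)s}{1-\lambda s},\qquad \mathrm{dn}^2=\frac{(1-\lambda)(2+\lambda-\lambda s)}{2(1-\lambda s)} .$$

Since $d\varphi=\mathrm{dn}\,d\chi$, we get $U_\lambda=\frac12(1-\lambda^2)s^2(d\chi/dz)^2$.

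Put $u=4z+\pi$ and $\phi=4\chi+\text{const}=h(u)$, with $h(0)=0$. Measure $t$ and $x$ in units of $1/(2\sqrt{1-\lambda^2})$. The equation becomes

$$\phi_{tt}-\phi_{xx}+\mathcal U'(\phi)=0,\qquad \mathcal U(h(u))=h'(u)^2(1-\cos u),\tag{1}$$

where

$$h'(u)^2=\frac{2(1+\lambda)}{(1-\lambda s)(2+\lambda-\lambda s)},\qquad s=\sin\frac u2 .$$

Thus $h'-1$ and its derivatives are $O(\lambda)$. The potential $\mathcal U$ is smooth and periodic, with $\mathcal U''=1$ at every vacuum. We consider smooth solutions of finite energy, which are global because $\mathcal U''$ is bounded.

The large $(+)$ and small $(-)$ kink profiles are $H_\pm(y)=h(\pm4\arctan e^{-y})$. Their masses $m_+=M$ and $m_-=m$ are

$$m_\pm=2\int_0^{2\pi}h'(\pm u)^2\sin\frac u2\,du=8+(4\pm3\pi)\lambda+O(\lambda^2),$$

so that

$$v_*^2\equiv1-\frac{m^2}{M^2}=\frac{3\pi}{2}\lambda+O(\lambda^2).\tag{2}$$

The energy density, momentum density and stress are

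$$e=\tfrac12(\phi_t^2+\phi_x^2)+\mathcal U,\qquad p=-\phi_t\phi_x,\qquad \sigma=e-2\,\mathcal U .$$

They satisfy $e_t+p_x=0$ and $p_t+\sigma_x=0$.

A symmetric kink-antikink pair is even in $x$. For even fields, integrals run over $x\ge0$ and $E=\int e$ is half of the total energy. We write $\boldsymbol\phi=(\phi,\phi_t)$ and

$$\|\mathbf g\|^2=\int(g_1^2+g_{1x}^2+g_2^2),\qquad \Omega(\mathbf f,\mathbf g)=\int(f_1g_2-f_2g_1).$$

A kink with profile $H=H_\pm$, position $X$ and velocity $V$ is

$$\mathbf H_{X,V}=\big(H(\gamma(x-X)),\,-\gamma VH'(\gamma(x-X))\big),\qquad \gamma=(1-V^2)^{-1/2}.$$

Throughout, kink velocities stay in a compact subset of $(-1,1)$ and $\lambda$ in a compact subset of $[0,1)$. The positive constants $c,C$ depend only on these sets, and $\asymp$ means comparable up to such constants.

We need the standard stability property of a kink [6,22]. On the whole line, $\mathbf H_{X,V}$ is a critical point of $\int(e-Vp)$, with value $m_\pm/\gamma$ and second variation

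$$\tfrac12\int\left[(g_2+Vg_{1x})^2+\gamma^{-2}g_{1x}^2+\mathcal U''(H)g_1^2\right].$$

The operator $-\partial_y^2+\mathcal U''(H)$ has the nodeless zero mode $H'$ and essential spectrum $[1,\infty)$. The form is therefore coercive under either of the conditions $\mathbf g\perp\partial_X\mathbf H$ or $\Omega(\partial_V\mathbf H,\mathbf g)=0$. The second condition excludes the zero mode because $|\Omega(\partial_X\mathbf H,\partial_V\mathbf H)|=m_\pm\gamma^3$.

This property localizes. Take weights with $|\zeta|+c\le\omega\le1$ everywhere and $(\omega,\zeta)=(1,V)$ for $x\ge X/2$. For large $X$, under either condition,

$$\int\left[\tfrac\omega2\left(g_2^2+g_{1x}^2+\mathcal U''(H)g_1^2\right)+\zeta g_2g_{1x}\right]\ge c\|\mathbf g\|^2 .\tag{3}$$

To see this, split $\mathbf g$ with a quadratic partition of unity varying on $[X/2,3X/4]$, at a cost $O(\|\mathbf g\|^2/X)$. The inner part has a positive definite integrand, and the outer part is the single-kink form.

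Now let $d$ be the small distance from $\boldsymbol\phi$ to the translates of $\mathbf H_{X,V}$, attained at $X$. Taylor expansion and (3) give

$$cd^2-Ce^{-X/2}\le\int(\omega e-\zeta p)-\frac{m_\pm}{\gamma}\le Cd^2+Ce^{-X/2}.\tag{4}$$

## III. Scattering

As in Ref. [14], the initial data are read off at $t=0$ from

$$\phi=H\big(\gamma(x-X_i+vt)\big)+H\big(\gamma(-x-X_i+vt)\big)-H(-\infty),\tag{5}$$

with $\gamma=\gamma(v)$. Up to symmetries of the model, this covers every symmetric collision of a kink with its antikink.

**Theorem.** *Fix $v_0<1$. There are $\lambda_0>0$ and $q>0$ with the following property. Let $0<\lambda<\lambda_0$, $\Delta=\lambda^2|\ln\lambda|^q$ and $0<v\le v_0$. Let $X_i$ be large enough, depending on $\lambda$ and $v$. Then:*

*(a) small kinks with $\Delta\le v^2\le v_*^2-\Delta$ emerge as one pair of small kinks;*

*(b) small kinks with $v^2\ge v_*^2+\Delta$ emerge as one pair of large kinks;*

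*(c) large kinks emerge as one pair of small kinks.*

*More precisely, in each case there are $v_f>0$ and a function $X(t)$, with $X(t)/t\to v_f$, such that for all sufficiently large $t$*

$$\big\|\boldsymbol\phi(t)-\mathbf H^{\rm out}_{X(t),v_f}\big\|^2\le\Delta,\qquad \Big|v_f^2-1+\frac{m_{\rm out}^2}{m_{\rm in}^2}(1-v^2)\Big|\le\Delta .\tag{6}$$

Here $m_{\rm in}$ and $m_{\rm out}$ are the masses of the incoming and outgoing species.

### A. Separated Pairs

The even sine-Gordon two-solitons and breathers are [1]

$$u=4\arctan\frac{f(t)}{\cosh kx},\qquad \ddot f=(k^2-1)f,\qquad \dot f^2=k^2+(k^2-1)f^2 .\tag{7}$$

Their energy on the half-line is $8k$. For large $|f|$ we set $f=\pm\frac12e^{kX}$ and $\dot f=kVf$. Then $k=k(X,V)$ is the root close to $\gamma(V)$ of

$$k^{-2}=1-V^2+4\theta,\qquad \theta\equiv e^{-2kX}.\tag{8}$$

The sine-Gordon time derivative becomes the vector field $Z=V\partial_X-4k\theta\,\partial_V$, which preserves $k$. The deformed configuration $(h(u),\partial_th(u))$ is

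$$\mathbf A(X,V)=\big(H(y),-kVH'(y)\big),\qquad y=\ln(2\cosh kx)-kX .$$

We fix a large $X_0$ and work with $X\ge X_0-1$, where $k\ge0.9$. The difference $\mathbf A-\mathbf H_{X,V}$ and its derivatives are $O(e^{-X/2})$ in $L^2\cap L^\infty$.

Using $H''=\mathcal U'(H)$, Eq. (8) and $\mathrm{sech}^2kx=4\theta e^{-2y}$, we find

$$ZA_1=A_2,\qquad ZA_2=A_{1xx}-\mathcal U'(A_1)+r,\tag{9}$$

with

$$r=8k^2\theta\,e^{-y}\,(H'\cosh y)'=\frac{64k^2\theta\,h''(u)}{1+e^{2y}} .$$

The residual is small both in $\lambda$ and in the overlap $\theta$, which is what allows arbitrarily slow kinks. With $\partial_j$ denoting $\partial_X$ or $\partial_V$,

$$|r|\le C\lambda\theta,\qquad \|r\|_{L^2}+\|\partial_jr\|_{L^2}\le C\lambda X^{3/2}\theta .\tag{10}$$

The energy of $\mathbf A$ is

$$\int H'(y)^2\left[k^2\tanh kx+\tfrac{k^2}2(1-\tanh kx)^2+2k^2\theta\right]dx=m_\pm k+O(\lambda\theta).\tag{11}$$

Indeed, the first term equals $m_\pm k-k\int_{-\infty}^{y(0)}H'^2dy$. This tail and the other two terms are each $O(\theta)$. The three contributions are linear in $H'^2=4(1+O(\lambda))\,\mathrm{sech}^2y$, and they cancel at $\lambda=0$, where the energy is $8k$.

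By the implicit function theorem, a solution close to this family can be written as

$$\boldsymbol\phi=\mathbf A(X,V)+\mathbf g,\qquad \Omega(\partial_j\mathbf A,\mathbf g)=0 .$$

We define

$$b=(\dot X-V,\ \dot V+4k\theta),\qquad S=|V|+\theta^{1/2},\qquad \nu=1-m_\pm^2/E^2 .$$

Let $\psi=\psi_0(x/X)$, where $\psi_0$ rises smoothly from $0$ to $1$ on $[\frac14,\frac12]$. With $G=\mathcal U(A_1+g_1)-\mathcal U(A_1)-\mathcal U'(A_1)g_1$, put

$$\mathcal F=\int\left[\tfrac12g_2^2+\tfrac12g_{1x}^2+G+V\psi g_2g_{1x}+rg_1\right].$$

**Lemma 1.** *As long as $\|\mathbf g\|$ is small and $X\ge X_0-1$,*

$$|b|+|k-E/m_\pm|+|V^2-\nu-4\theta|\le C(\lambda\theta+\|\mathbf g\|^2),\tag{12}$$

$$c\|\mathbf g\|^2-C\lambda^2\theta^{5/4}\le\mathcal F\le C\|\mathbf g\|^2+C\lambda^2\theta^{5/4}.\tag{13}$$

*If also $\|\mathbf g\|^2\le S/X$, then*

$$|\dot{\mathcal F}|\le CS\left(\|\mathbf g\|^2/X+\lambda^2\theta^{5/4}\right).\tag{14}$$

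*Proof.* Let $B=b_1\partial_X+b_2\partial_V$ and $\mathcal L\mathbf g=(g_2,\ g_{1xx}-\mathcal U''(A_1)g_1)$. Let

$$\mathcal N=\mathcal U'(A_1+g_1)-\mathcal U'(A_1)-\mathcal U''(A_1)g_1=O(g_1^2).$$

Then $\dot{\mathbf g}=\mathcal L\mathbf g-(0,\mathcal N+r)-B\mathbf A$, and $\mathcal L$ is antisymmetric with respect to $\Omega$. Differentiating (9) in the parameters and using the orthogonality conditions gives

$$\Omega(\mathcal L\partial_j\mathbf A,\mathbf g)=\Omega(Z\partial_j\mathbf A,\mathbf g)+\int g_1\partial_jr .\tag{15}$$

The time derivative of the orthogonality conditions is therefore

$$\Omega(\partial_j\mathbf A,B\mathbf A)-\Omega(B\partial_j\mathbf A,\mathbf g)=-\int g_1\partial_jr-\int(\mathcal N+r)\,\partial_jA_1 .$$

The matrix multiplying $b$ is uniformly invertible, and $\partial_jA_1$ is bounded in $L^1\cap L^\infty$. Hence (10) gives the bound on $b$.

In the expansion of $E$ about $\mathbf A$, the linear term is $\Omega(Z\mathbf A,\mathbf g)+\int rg_1=\int rg_1$. Equations (10), (11) and (8) then give the rest of (12). The bounds (13) follow from (3) and (10).

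For (14), set $T=Z+V\psi\partial_x$. Integration by parts yields

$$\begin{aligned}\dot{\mathcal F}={}&-V\!\int\psi_x\left(\tfrac12g_2^2+\tfrac12g_{1x}^2-G\right)+\int(V\psi)_t\,g_2g_{1x}+\int\mathcal N\,TA_1\\&+\int\left[g_1(Z+B)r-V\psi rg_{1x}-rBA_1\right]\\&-\Omega\big((\mathcal L+V\psi\partial_x)B\mathbf A,\mathbf g\big)+V\!\int\psi_xg_1BA_2 .\end{aligned}$$

Since $(\partial_X+\partial_x)\mathbf H=0$, both $T\mathbf A$ and $T\partial_j\mathbf A$ are $O(|V|e^{-X/2}+\theta)$ in $L^2\cap L^\infty$. Using (15) in the last line, the three lines are bounded by constant multiples of

$$\Big(\frac SX+|b|\Big)\|\mathbf g\|^2,\qquad \lambda X^{3/2}\theta\,(S+|b|)\|\mathbf g\|+\lambda\theta|b|,\qquad \frac SX\,|b|\,\|\mathbf g\| .$$

Insert (12), and use $\theta^{1/2}\le S$ and the exponential decay of $\theta$ in $X$. Young's inequality gives (14). ∎

### B. Final Velocities

Estimate (14) allows the error to grow like a power of $X$, so it cannot reach $t=\infty$. For that we use a different argument, valid for solutions of any size and without symmetry.

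The conservation laws imply that there is a function $\Phi(t,x)$, unique up to an affine term, with

$$\Phi_{xx}=e,\qquad \Phi_{tx}=-p,\qquad \Phi_{tt}=\sigma .$$

It is convex in $x$. Along a line of velocity $w$,

$$(\partial_t+w\partial_x)^2\Phi=(\phi_x+w\phi_t)^2+\frac{1-w^2}{2}\left(\phi_t^2-\phi_x^2-2\,\mathcal U\right).\tag{16}$$

For linear waves the last bracket averages to zero, by the virial identity. The nonlinear corrections have no definite sign. However, where a wide parabola touches $\Phi$ from above, the energy density is so small that these corrections are integrable in time.

To use this, let $|\xi|+\rho\le1$ and $0<\alpha\le\beta$, and define

$$F(t)=\max_{|w-\xi|\le\rho}\left[\Phi(t,wt)-\frac{(w-\xi)^2\,t}{2\beta}\right].$$

The function $F$ is Lipschitz. At almost every $t$, with $w$ a maximizer,

$$F'(t)=(\Phi_t+w\Phi_x)(t,wt)-\frac{(w-\xi)^2}{2\beta}.\tag{17}$$

Starting from $t_0>0$, put

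$$\tau_n=(\alpha t_n)^{1/3},\qquad t_{n+1}=t_n+\tau_n,\qquad D_n=\frac{F(t_{n+1})-F(t_n)}{\tau_n}.$$

**Lemma 2.** *Suppose that $\tau_n$ exceeds a large constant, that $\rho t_n\ge12\tau_n$, and that a maximizer at time $t_n$ satisfies $|w-\xi|\le\rho/2$. Then*

$$D_n-D_{n-1}\ge-\frac{C\tau_n^{1/2}}{\beta t_n}.\tag{18}$$

*If these hypotheses hold at $t_1,\dots,t_n$, then $D_n\ge D_0-C\beta^{-1}(\alpha t_0)^{-1/6}$.*

*Proof.* Write $t=t_n$, $\tau=\tau_n$, $x_0=wt$ and $a=1/(\beta t)\le\tau^{-3}$. Note that $\tau/2\le\tau_{n-1}\le\tau$. Maximality gives

$$\int(6\tau-|y|)_+\,e(t,x_0+y)\,dy=\Phi(t,x_0+6\tau)+\Phi(t,x_0-6\tau)-2\Phi(t,x_0)\le36a\tau^2 .$$

The energy within distance $3\tau$ of $x_0$ is thus at most $12a\tau$. By causality, the same bound holds on each time slice of the slab

$$(t+s,\ x_0+ws+y),\qquad |s|\le\tau,\quad |y|\le L\equiv\tau^{1/2}.$$

This energy is small. It bounds the variation of $\int^\phi\sqrt{2\mathcal U}$ on a slice, and also the minimum of $\mathcal U$ there. So $\phi$ stays near a single vacuum in the slab, and its deviation $g$ from that vacuum obeys

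$$\sup_yg^2+\int g^2dy\le Ca\tau .\tag{19}$$

Let $\kappa(y)$ be a smooth, even, nonnegative bump of unit integral, rescaled to $[-L,L]$. Define

$$\bar\Phi(s)=\int\kappa(y)\,\Phi(t+s,x_0+ws+y)\,dy,\qquad I_j(s)=\int\kappa^{(j)}g^2\,dy ,$$

so that $|I_j|\le Ca\tau L^{-1-j}$. The field equation gives

$$\phi_t^2-\phi_x^2-2\,\mathcal U=\tfrac12(\partial_t^2-\partial_x^2)g^2+O(|g|^3).$$

In the slab coordinates, $\partial_t=\partial_s-w\partial_y$. Dropping the square in (16) and using (19), we obtain

$$\bar\Phi''\ge\frac{1-w^2}{4}\left[I_0''+2wI_1'-(1-w^2)I_2\right]-C\,\frac{(a\tau)^{3/2}}{L}.$$

Integrate against the tent function that equals $1$ at $s=0$ and vanishes at $s=-\tau_{n-1}$ and $s=\tau$. The left side becomes the difference of the two chord slopes of $\bar\Phi$. After integration by parts, the four terms on the right are bounded by constant multiples of

$$\frac aL,\qquad \frac{a\tau}{L^2},\qquad \frac{a\tau^2}{L^3},\qquad \frac{\tau(a\tau)^{3/2}}{L}.$$

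Each is at most $a\tau^{1/2}$.

It remains to compare $F$ with $\bar\Phi$. Let $l(s)=(w-\xi)^2(t+s)/(2\beta)$, which is affine in $s$. Averaging over the admissible velocities $w+y/(t+s)$ gives

$$F(t+s)\ge\bar\Phi(s)-l(s)-CaL^2 .$$

Convexity in $x$ gives $F(t)\le\bar\Phi(0)-l(0)$. Hence $D_n-D_{n-1}\ge-Ca\tau^{1/2}-CaL^2/\tau$, which is (18). The sum of the errors is at most $C\beta^{-1}\int_{t_0}^\infty(\alpha t)^{-1/6}\,dt/t$. ∎

**Proposition 1.** *For every $\lambda\in[0,1)$ and every finite-energy solution, the measures $t\,e(t,\xi t)\,d\xi$ converge weakly as $t\to\infty$. If a continuous curve $X(t)$ keeps an energy bounded away from zero within a fixed distance of it, then $X(t)/t$ converges.*

*Proof.* Let $E_{\rm tot}$ be the total energy, and normalize $\Phi_x=-\int_x^\infty e$. Fix $|\xi|<1$, and take $\rho=1-|\xi|$ and $\alpha=\beta$ with $\beta E_{\rm tot}\le\rho/2$. Since $|\Phi_x|\le E_{\rm tot}$, every maximizer has $|w-\xi|\le\rho/2$, and

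$$0\le F(t)-\Phi(t,\xi t)\le\tfrac12\beta E_{\rm tot}^2\,t .$$

The slopes $D_n$ are bounded, and by Lemma 2 their decreases are summable. So they converge, and $F(t)/t$ converges. As $\beta$ is arbitrarily small, $\Phi(t,\xi t)/t$ converges too.

These functions of $\xi$ are convex and uniformly Lipschitz. For $|\xi|>1$ their derivatives converge, by finite speed of propagation. They therefore converge on the whole line, and their second derivatives $t\,e(t,\xi t)$ converge weakly.

Every limit point of $X(t)/t$ is an atom of the limiting measure, with mass bounded below. There are finitely many such atoms. By continuity the limit points form an interval, so there is only one. ∎

Thus every kink or bion that survives has a well-defined final velocity.

### C. Escape

**Proposition 2.** *Let $\lambda\in[0,1)$. Suppose that at some time an even solution satisfies*

$$\|\boldsymbol\phi-\mathbf H_{Y,V_1}\|\le\epsilon,\qquad 0<\epsilon\le cV_1,\qquad Y\ge4|\ln\epsilon| .$$

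*Then at all later times $\|\boldsymbol\phi-\mathbf H_{X(t),v_f}\|\le C\epsilon$, where $X(t)/t\to v_f>0$ and $v_f^2=\nu+O(\epsilon^2)$.*

*Proof.* Shift time so that the given instant is $t_0=Y/V_1$. Let $d(t)$ be the distance to the translates of $\mathbf H_{Y,V_1}$. Assume that $d\le\Lambda\epsilon$ on $[t_0,t_*]$. We will choose $\Lambda$ large and then $c$ small, which makes $Y$ large.

By (12), $|\dot X-V_1|\le C\Lambda\epsilon\le V_1/8$. Hence $X\ge\frac34V_1t$ and $e^{-X/2}\le C\epsilon^2$. The energy in $0\le x\le V_1t/4$ is at most $C_1\Lambda^2\epsilon^2$ for some constant $C_1$.

Normalize $\Phi_x=\int_0^xe$ and $\Phi_t=\int_x^\infty p$, and take

$$\xi=0,\qquad \rho=\frac{V_1}4,\qquad \alpha=V_1,\qquad \beta=\frac{V_1}{8C_1\Lambda^2\epsilon^2}.$$

A maximizer $w\ge0$ satisfies $w=\beta\Phi_x\le\rho/2$, so Lemma 2 applies. By (17),

$$J\equiv E-V_1F'-\frac{m_\pm}{\gamma(V_1)}=\Big(1-\frac{V_1w}2\Big)\int_0^{wt}e+\int_{wt}^\infty(e-V_1p)-\frac{m_\pm}{\gamma(V_1)} .$$

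By (4), $J\asymp d^2$ up to an error $C\epsilon^2$. By Lemma 2, the averages $J_n$ of $J$ over the steps $[t_n,t_{n+1}]\subset[t_0,t_*]$ obey

$$J_n\le J_0+C\Lambda^2\epsilon^2Y^{-1/6}.\tag{20}$$

To pass from averages to single instants, consider

$$R=\int\left[e-V_1\,\psi_0\Big(\frac{2x}{V_1t}\Big)\,p\right]-\frac{m_\pm}{\gamma(V_1)} .$$

This also satisfies (4), and the conservation laws give $|\dot R|\le C\Lambda^2\epsilon^2/t$. Over two consecutive steps, $R$ therefore changes by at most $C\Lambda^2\epsilon^2Y^{-2/3}$. This bounds $d^2$ on the first step, and hence $J_0$, in terms of $d(t_0)^2$. It also bounds $d^2$ on $[t_n,t_{n+2}]\cap[t_0,t_*]$ in terms of $J_n$. With (20),

$$d^2\le C\epsilon^2\left(1+\Lambda^2Y^{-1/6}\right)\quad\text{on }[t_0,t_*],$$

where $C$ does not depend on $\Lambda$. This improves the assumption, which therefore holds for all time.

Proposition 1 provides $v_f$, and $|v_f-V_1|\le C\epsilon$. Finally, (12) gives $\dot X^2=\nu+O(\epsilon^2)$ with $\dot X>0$. The same estimate then holds for $v_f^2$. ∎

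The argument extends to any number of kinks. We include this because final states with up to four pairs were observed in Ref. [14].

**Proposition 3.** *Fix $\lambda\in[0,1)$, a chain of $N$ kinks and antikinks with matching vacua, and velocities $V_1<\dots<V_N$. Suppose that at time $t_0$ a solution is within $\epsilon$, in $H^1\times L^2(\mathbb R)$, of their superposition centered at the points $V_jt_0$. If $\delta=\epsilon+t_0^{-1/12}$ is small enough, the solution stays forever within $C\delta$ of such a superposition, with centers obeying $|\dot X_j-V_j|\le C\delta$. The constants depend on the chain and its velocities.*

*Proof.* Let $m_j$ be the masses and $\gamma_j=\gamma(V_j)$. Define

$$c_j=\gamma_{j+1}V_{j+1}-\gamma_jV_j>0,\qquad \xi_j=\frac{\gamma_{j+1}-\gamma_j}{c_j},\qquad E_j=\sum_{i>j}m_i\gamma_i .$$

The rapidity of $\xi_j$ is the mean of those of $V_j$ and $V_{j+1}$. Build $F_j$ around $\xi_j$, with small fixed $\rho$ and $\alpha=\beta$, using the normalization

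$$\Phi_x=E_j-\int_x^\infty e,\qquad \Phi_t=\int_x^\infty p-\xi_jE_j .$$

Let $d$ be the distance to the superpositions with these velocities, and assume $d\le\Lambda\delta$. We omit errors that are exponentially small in $t$. Differentiating the orthogonality conditions for the optimal centers gives $|\dot X_j-V_j|\le Cd$, so the kinks stay out of the sectors $|x/t-\xi_j|\le\rho$. In these sectors $\Phi_x=O(d)$. The maximizers thus satisfy $w_j-\xi_j=\beta\Phi_x$, and Lemma 2 applies.

By (17), $F_j'=\int_{w_jt}^\infty(p-\xi_je)+O(\beta d^2)$. With $w_0=-\infty$ and $w_N=\infty$, it follows that

$$J\equiv\gamma_1\!\int_{\mathbb R}(e-V_1p)-\sum_jc_jF_j'-\sum_jm_j=\sum_j\Big[\gamma_j\!\int_{w_{j-1}t}^{w_jt}(e-V_jp)-m_j\Big]+O(\beta d^2).$$

The localization leading to (4), applied around each kink, shows that $J\asymp d^2$ for small $\beta$. By Lemma 2, the step averages of $J$ exceed the first one by at most $Ct_0^{-1/6}$.

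Smoothing the sharp cuts across the sectors gives a functional $R\asymp d^2$ with $|\dot R|\le Cd^2/t$. As before, we get $d^2\le C\delta^2(1+\Lambda^2t_0^{-2/3})$, which closes the argument. ∎

### D. Stages of a Collision

From now on $\lambda$ is small and $\ell=|\ln\lambda|$. For either species, $-C\lambda\le\nu\le v_0^2+C\lambda$. By (12), $|V|$ then stays below a fixed number smaller than $1$, provided $X_0$ was chosen large.

**Approach.** *The data (5) reach $X=X_0$ with $V<0$ and $\|\mathbf g\|\le C\lambda$.*

Put $\delta_i=e^{-X_i/2}$ and $\bar k=E/m_{\rm in}$. Initially $\|\mathbf g\|\le C\delta_i$, and $E=m_{\rm in}\gamma(v)+O(\delta_i)$. We take $X_i$ so large that $X_i\delta_i\le\lambda^3v^2$. Assume that

$$\|\mathbf g\|^2\le\lambda e^{-2.1\bar kX}+\delta_i .\tag{21}$$

By (12), $k$ is close to $\bar k$, so $\theta\ge e^{-2.1\bar kX}$ and $\theta^{5/4}\le e^{-2.4\bar kX}$. Also $V^2\asymp v^2+\theta$. Thus $V$ remains negative, $-\dot X\asymp S$ and $\|\mathbf g\|^2\le S/X$. Equations (13) and (14) give

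$$\left|\frac{d\mathcal F}{dX}\right|\le C\left(\frac{\max(\mathcal F,0)}{X}+\lambda^2e^{-2.4\bar kX}\right).$$

Since $\int_X^\infty(s/X)^Ce^{-2.4\bar ks}ds\le Ce^{-2.4\bar kX}$, Gronwall's inequality yields

$$\|\mathbf g\|^2\le CX_i^C\delta_i^2+C\lambda^2e^{-2.4\bar kX}.$$

This improves (21) for small $\lambda$ and large $X_i$, and proves the claim.

**Passage.** *A pair arriving at $X_0$ with $V<0$ and $\|\mathbf g\|\le\eta_0\le\sqrt\lambda$ becomes, after a bounded time, a pair of the other species. It then has $X=X_0+o(1)$, $V\ge c$ and $\|\mathbf g\|\le C(\eta_0+\lambda)$.*

By (12), $k\ge1-C\lambda$ and $|V|\ge c$. Take the solution (7) with the same $(X_0,V)$. As long as $|f|\le\frac12e^{kX_0}$ we have $\dot f^2\ge\frac12$. After a bounded time, $(f,\dot f)$ has therefore become $(-f,\dot f)$. This corresponds to $\mathbf A(X_0,-V)$ for the other species.

The residual of $h(u)$ in (1) is

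$$h''(u)\left(u_t^2-u_x^2+2-2\cos u\right),$$

which is $O(\lambda)$ in $L^2$. Since $\mathcal U'$ is Lipschitz, the energy estimate for $\phi-h(u)$ on a bounded time interval proves the claim.

**Separation.** *There is a constant $q_0$ with the following property. Let a pair leave a passage with $\|\mathbf g\|\le\lambda\ell^{\,n}$, for a fixed $n\ge1$, and put $\eta=\lambda\ell^{\,n+q_0}$.*

- *If $\nu\ge\eta^2\ell$, the pair escapes, and Proposition 2 applies with $\epsilon=2\eta$.*
- *If $\nu\le-\eta^2\ell$, the pair returns to $X_0$ with $V<0$ and $\|\mathbf g\|\le\eta$.*

Consider the time interval on which $\|\mathbf g\|\le\eta$, $X\le4\ell$ and the pair has not returned. By (12), $S\ge c|\nu|^{1/2}$, so $\|\mathbf g\|^2\le S/X$. We show that

$$\int\frac SX\,dt\le C\ln\ell,\qquad \int S\,\theta^{5/4}\,dt\le C .\tag{22}$$

If $\nu>0$, Eq. (12) gives $\dot X\asymp V\asymp S$. Then (22) follows by using $X$ as the integration variable.

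If $\nu<0$, Eq. (12) and $V^2\ge0$ give

$$\frac{|\nu|}5\le\theta\le V^2+|\nu|,\qquad |b|\le C\Big(\lambda+\frac1\ell\Big)\theta,\qquad \dot V\le-3\theta .$$

In particular $X<2\ell$ and $\int\theta\,dt\le1$, which proves the second bound in (22). The velocity changes sign at most once, and $V=\dot X+O(\theta)$. Hence $\int|V|X^{-1}dt\le C\ln\ell$. Moreover, $S\le C|V|$ except when $V^2\le|\nu|$. That exception lasts at most $C|\nu|^{-1/2}$, and during it $S\le C|\nu|^{1/2}$. This proves the first bound.

Equations (13), (14) and (22) now give $\|\mathbf g\|^2\le\ell^{\,C}\lambda^2\ell^{\,2n}$, with $C$ independent of $n$ and $q_0$. For large $q_0$ this improves the assumption $\|\mathbf g\|\le\eta$.

When $\nu>0$, the pair thus reaches $X=4\ell$ with $V\ge c\,\eta\sqrt\ell$. There $\|\boldsymbol\phi-\mathbf H_{X,V}\|\le\eta+C\lambda^2\le2\eta$, so the hypotheses of Proposition 2 hold.

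When $\nu<0$, we have $\dot V\le-3|\nu|/5$ with $V$ bounded, so the stage ends in finite time. It can only end at $X_0$, with $V<0$.

We now fix $q=4q_0+6$ and combine the stages.

### E. Small Kinks Scattering

For incoming small kinks, $E=m\gamma(v)+O(\delta_i)$. The approach and the first passage produce a pair of large kinks, with $\|\mathbf g\|\le\lambda\ell$ and

$$\nu=1-\frac{M^2}{E^2}=\frac{v^2-v_*^2}{1-v_*^2}+O(\delta_i).$$

If $v^2\ge v_*^2+\Delta$, this pair escapes. Proposition 2 gives (6), that is,

$$v_f^2=\frac{v^2-v_*^2}{1-v_*^2}+O(\Delta).$$

This proves part (b).

If $\Delta\le v^2\le v_*^2-\Delta$, the large pair turns around and returns with $\|\mathbf g\|\le\lambda\ell^{1+q_0}$. A second passage restores the small kinks, with $\|\mathbf g\|\le\lambda\ell^{2+q_0}$ and $\nu=v^2+O(\delta_i)$. In the next separation stage $\eta=\lambda\ell^{2+2q_0}$, so $\eta^2\ell=\Delta/\ell\le\nu$. The pair escapes, and (6) holds with $v_f^2=v^2+O(\Delta)$. This proves part (a).

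In this regime, a reflection of small kinks therefore consists of two crossings, with a transient pair of large kinks between them. By (12), that pair reaches the half-separation

$$X_{\max}=\tfrac12\ln\frac{4}{v_*^2-v^2}+o(1).$$

By (2), the transition from reflection to creation of large kinks is confined to

$$v=v_*+O\!\left(\lambda^{3/2}|\ln\lambda|^q\right),\qquad v_*\simeq\sqrt{3\pi\lambda/2}.$$

Outside this narrow window, capture into a bion is possible only for $v<\lambda|\ln\lambda|^{q/2}$. In this sense the critical velocity vanishes at least linearly in $\lambda$, up to logarithms.

For comparison, the closed expressions for the masses [13] give $M\approx1.1215$ and $m\approx0.9526$ at $\lambda=0.07$, in the original units. Hence $v_*\approx0.528$, while the threshold reported in Ref. [14] is $0.53$. This is only a consistency check, since we have not estimated $\lambda_0$.

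### F. Large Kinks Scattering

For incoming large kinks, $E=M\gamma(v)+O(\delta_i)$. The approach and one passage produce a pair of small kinks with

$$\nu=1-\frac{m^2}{E^2}=v_*^2+(1-v_*^2)v^2+O(\delta_i).$$

By (2), $\nu\ge c\lambda\gg\Delta$ for every $v>0$. The pair escapes, and (6) holds with

$$v_f^2=v_*^2+(1-v_*^2)\,v^2+O(\Delta).$$

This proves part (c) and completes the proof of the Theorem. ∎

Large kinks therefore have no critical velocity and no resonance windows in this regime. By (6), the final state contains no additional pair. The rest energy released is of order $\lambda$, and all but $O(\Delta)$ of it becomes kinetic energy of the small kinks. Even as $v\to0$, they leave with velocity close to $v_*$.

## IV. Conclusion

For small $\lambda$, we have determined the outcome of symmetric kink-antikink collisions in the model $U_\lambda(\chi)$ for all later times. The result covers every velocity up to $v_0$ for large kinks. For small kinks it omits two intervals of velocity whose lengths vanish with $\lambda$. The mass ratio fixes the conversion threshold and the three laws for the final velocity.

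The proof uses only that $h'$ is smooth, periodic and equal to $1+O(\lambda)$ together with its derivatives, and that $M-m\asymp\lambda$. It therefore applies to the DSG potential $\frac12(\lambda+\cos2\chi)^2$ as well. There $h'=\sqrt{1-\lambda^2}/(1-\lambda\sin\frac u2)$ and $v_*^2=2\pi\lambda+O(\lambda^2)$.

Some of the numerical findings of Ref. [14] remain unproved. They include the resonance windows, the non-monotonic critical velocity and the production of several pairs at large $\lambda$. For those values of $\lambda$, Propositions 1–3 show that final velocities exist and that a receding chain with little radiation persists forever. They do not predict which chain a collision produces. The ultrarelativistic limit and a lower bound on the radiated energy are also left for future work.
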